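\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}

\title{The instability threshold of the circular law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an $N\times N$ matrix with i.i.d.\ entries, normalized so that the circular law holds. Its eigenvalue condition numbers have order $\sqrt N$, which describes the response of the spectrum to infinitesimal perturbations. We determine what the worst perturbation of finite size can do, and find an all-or-nothing transition. For any $\e>0$, with probability tending to one:
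\begin{enumerate}[(i)]
\item the circular law holds for $X+E$ simultaneously for all $E$ of Hilbert--Schmidt norm at most $N^{-1/2-\e}$, hence for all $E$ of operator norm at most $N^{-1-\e}$;
\item perturbations of operator norm $N^{-1+\e}$ produce every limiting spectral distribution whose logarithmic potential lies below that of the circular law, and perturbations of norm $\oo(1)$ produce no other;
\item a perturbation of operator norm $N^{-1+\e}$ merges all but $\oo(N)$ eigenvalues into a single Jordan block.
\end{enumerate}
The proof finds an approximate copy of a truncated annihilation operator inside $X$, and then applies a quantitative pole placement theorem which holds for general matrices.
\end{abstract}

\noindent{\it Keywords:} nonnormal matrices, circular law, condition number, pseudospectrum, Wilkinson's problem.

\tableofcontents

\section{Introduction}

\subsection{The circular law.}
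In this article $X$ is an $N\times N$ matrix whose entries are independent copies of $N^{-1/2}\mathsf x$, where
\begin{equation}\label{model}
\E\mathsf x=0,\qquad \E|\mathsf x|^2=1,\qquad \E|\mathsf x|^p<\infty\ \text{ for all }p,
\end{equation}
and $\mathsf x$ is either real or satisfies $\E\mathsf x^2=0$. Gaussian entries give the real and complex Ginibre ensembles \cite{Gin}. For a matrix $A$ with eigenvalues $\lambda_i$ we write $\mu_A=\frac1N\sum\delta_{\lambda_i}$. The circular law \cite{Bai,TV} states that $\mu_X$ converges to the uniform distribution $\mu_\circ$ on the unit disk. The logarithmic potential of a measure $\nu$ is $U^\nu(z)=\int\log|z-w|\,\nu(\rd w)$, and that of $\mu_\circ$ is
\[
U(z)=\tfrac12(|z|^2-1)\ \text{ if }|z|\le1,\qquad U(z)=\log|z|\ \text{ if }|z|\ge1 .
\]

\subsection{Condition numbers.}
Let $L_i,R_i$ be biorthogonal left and right eigenvectors of $X$. At first order, a perturbation $E$ moves $\lambda_i$ by at most $\mathscr O_{ii}^{1/2}\|E\|$, where $\mathscr O_{ii}=\|L_i\|^2\|R_i\|^2$ is the diagonal overlap.

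For the complex Ginibre ensemble, Chalker and Mehlig \cite{CM} found that its mean is $N(1-|\lambda_i|^2)$. Bourgade and Dubach \cite{BD} proved that the ratio of $\mathscr O_{ii}$ to this mean converges to an inverse Gamma variable (see also Fyodorov \cite{Fyo}). They computed the correlations between overlaps, and deduced the volume of the $\delta$-pseudospectrum in the regime where $\delta\to0$ before $N\to\infty$.

Much of this picture is now known to be universal. Nearly optimal lower and upper bounds on $\mathscr O_{ii}$ are in \cite{CEHS,EJ}, its limiting law was extended to i.i.d.\ matrices by Osman \cite{Osm}, and the decay of overlaps with the distance between eigenvalues by Cipolloni, Erd\H os and Xu \cite{CEX}. The stability of outliers is studied in \cite{DFT}.

\subsection{Finite perturbations.}
Condition numbers linearize the following question: \emph{which spectra can $X+E$ have, if $\|E\|\le\delta$?} The pseudospectrum \cite{TE} only lists the positions that one eigenvalue can take. If the linear theory could be extrapolated, eigenvalues would move by $\delta\sqrt N$. They would then travel one spacing at $\delta=N^{-1}$, and a macroscopic distance only at $\delta=N^{-1/2}$.

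Results on finite perturbations mostly concern random $E$, which is benign. An independent Gaussian perturbation displaces eigenvalues diffusively \cite{BD}, and the resulting fluctuations of linear statistics are Gaussian and of order one \cite{BCH}. Small noise even regularizes an ill-behaved spectrum \cite{Sni,GWZ,BKMS}.

For worst-case $E$, the classical problem is Wilkinson's \cite{Wil}: find the distance from a matrix to those with a multiple eigenvalue. Demmel \cite{Dem} studied it for random matrices. In infinite dimension, the theorem of Apostol, Foia\c s and Voiculescu \cite{AFV} on norm limits of nilpotents shows that a spectrum can collapse under arbitrarily small perturbations. Berg's technique \cite{Berg,Her} gives finite-dimensional versions for normal matrices. We are not aware of an earlier result locating the size at which the circular law breaks down, even for Ginibre matrices.

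We show that the linear theory fails as badly as possible, as soon as it can. At the scale where one eigenvalue can be moved by one spacing, up to a factor $N^\e$, almost the whole spectrum can be prescribed.

\subsection{Main results.}
Let $W_1$ be the Wasserstein distance and define
\[
\mathscr M=\{\nu\text{ probability measure on }\{|z|\le1\}\ :\ U^\nu\le U\text{ on }\C\}.
\]
This set is convex and compact. It contains $\delta_0$, the uniform law on any circle $\{|z|=t\}$ with $t\le e^{-1/2}$, and any measure obtained from $\mu_\circ$ by collapsing disjoint subdisks to their centers. Perturbations are always allowed to be complex.

\begin{theorem}[The instability threshold]\label{thm:main}
Assume \eqref{model} and fix $\e>0$. The following convergences hold in probability.
\begin{enumerate}[(i)]
\item $\sup\{W_1(\mu_{X+E},\mu_\circ):\|E\|_\HS\le N^{-1/2-\e}\}\to0$.
\item If $\delta_N\to0$ and $\delta_N\ge N^{-1+\e}$, then the set $\{\mu_{X+E}:\|E\|\le\delta_N\}$ converges to $\mathscr M$ in the Hausdorff distance associated with $W_1$.
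\end{enumerate}
\end{theorem}

Since $\|E\|_\HS\le\sqrt N\|E\|$, the threshold is $N^{-1}$ in operator norm and $N^{-1/2}$ in Hilbert--Schmidt norm, and both exponents are sharp. The latter is the size of a single entry of $X$. There is no intermediate regime on the polynomial scale: norm $N^{-1+\e}$ already achieves everything that norm $\oo(1)$ can achieve.

Behind (ii) is an exact statement about individual eigenvalues.

\begin{theorem}[Prescribing the eigenvalues]\label{thm:place}
Fix $\e>0$, $\varrho\in(0,1)$ and $\nu\in\mathscr M$. Let $n/N\to\varrho^2$, and let $w_1,\dots,w_n$ be deterministic points of the closed unit disk, depending on $N$, whose empirical measure converges to $\nu$. With probability tending to one there is $E$ with $\|E\|\le N^{-1+\e}$ such that
\[
\prod_{j=1}^n(z-\varrho w_j)\quad\text{divides}\quad\det(z-X-E),
\]
and each eigenvalue of $X+E$ has only one Jordan block.
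\end{theorem}

Taking all $w_j=0$ and letting $\varrho\to1$ slowly gives a Jordan block of size $N-\oo(N)$. Together with Theorem \ref{thm:main}(i), this identifies the exponent in Wilkinson's problem for macroscopic multiplicities.

\begin{corollary}[Distance to a macroscopic Jordan block]\label{cor:wil}
Fix $\alpha\in(0,1)$. With probability tending to one, the distance from $X$ to the matrices having an eigenvalue of algebraic multiplicity at least $\alpha N$ is $N^{-1+\oo(1)}$ in operator norm and $N^{-1/2+\oo(1)}$ in Hilbert--Schmidt norm.
\end{corollary}

Two natural questions are not settled here. We do not determine the factor $N^{\oo(1)}$. Our argument also leaves $\oo(N)$ eigenvalues uncontrolled, so it does not give the distance from $X$ to the nilpotent matrices.

\subsection{About the proofs.}
Theorem \ref{thm:place} is proved with two successive perturbations. The first has norm $N^{-1+\e}$ and does not change the limiting spectral distribution, but it makes the spectrum exponentially unstable. The second is exponentially small and moves the eigenvalues.

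The first perturbation is built in Section \ref{sec:shift}. Let $S$ be a rescaled annihilation operator, truncated to a dimension slightly below $N$, so that its resolvent is exponentially large on most of the unit disk. We construct a matrix $K$, bounded from below, with $XK\approx KS$. To this end we pair coherent states for $S$, placed on a lattice, with holomorphic families of approximate eigenvectors of $X$.

Planting a model operator along approximate eigenvectors is a standard idea in operator approximation theory \cite{AFV,Her}, and coherent states are classical quasimodes \cite{Dav}. For a normal matrix this kind of construction costs at least the eigenvalue spacing $N^{-1/2}$. We gain a factor $\sqrt N$ because $X-z$ has many singular values of size $N^{-1+\e}$ at every point of the bulk. The holomorphic families come from spectral factorization and the Wiener--Masani determinant formula \cite{WM,Ros}. Their near orthogonality comes from the two-resolvent bound of \cite{CEX}, which is the universal form of the decay of overlaps found in \cite{BD}.

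The second perturbation is built in Section \ref{sec:poles}. The classical pole placement theorem \cite{Won} uses a perturbation of rank one, whose size need not be small when the resolvent is exponentially large. We use full rank perturbations instead. We show that the characteristic polynomial can be changed by any polynomial which is pointwise small compared with the adjugate matrix. The linearized problem is a division problem, which we solve by a $\bar\partial$ argument in the spirit of \cite{Hor}. The set $\mathscr M$ then appears through a Euclidean division.

Section \ref{sec:stab} proves stability, again from the two-resolvent bound, and concludes. The only inputs from random matrix theory are those of Proposition \ref{prop:known}.

\subsection{Notations and conventions.}
We write $A_z=A-z$, $\chi_A(z)=\det(z-A)$ and $|A|=(A^*A)^{1/2}$. Singular values are ordered as $s_1(A)\le s_2(A)\le\cdots$. The adjugate matrix satisfies $\|\adj A\|=\prod_{j\ge2}s_j(A)$. Lebesgue measure on $\C$ is $m$. The symbol $\oint$ denotes the normalized average over a circle, unless a differential is written. The constants $c,C>0$ may depend on fixed parameters but not on $N$, which is assumed large.

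\section{Estimates on singular values}

For $z\in\C$ and $\eta>0$ let
\[
Q_z(\eta)=\eta^2(X_z^*X_z+\eta^2)^{-1},\qquad
\wt Q_z(\eta)=\eta^2(X_zX_z^*+\eta^2)^{-1},
\]
and $u(z,\eta)=\log\det(X_z^*X_z+\eta^2)$. The matrices $Q_z$ and $\wt Q_z$ are smoothed projections on the right and left singular vectors of $X_z$ with singular value below $\eta$. We have $\tr Q_z=\tr\wt Q_z=\frac\eta2\partial_\eta u$.

Let $\omega=\omega(z,\eta)$ be the positive solution of
\[
\omega=\frac{\eta+\omega}{(\eta+\omega)^2+|z|^2}.
\]
Then $\omega\le1$, and $\omega=\sqrt{1-|z|^2}+\OO(\eta)$ on compact subsets of the open unit disk. Finally, set $d(z,w)=\min(|z-w|,|z-\bar w|)$.

\begin{proposition}[from \cite{YBK,AEK18,AEK,CES,CEX,PZ}]\label{prop:known}
Fix $r\in(0,1)$ and $\xi\in(0,1/100)$. There is an event $\mathcal A(r,\xi)$, of probability tending to one, on which $\|X\|\le3$ and the following hold.
\begin{enumerate}[(a)]
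\item For $|z|\le r$ and $N^{-1+\xi}\le\eta\le N$, and also for $|z|\le10$ and $N^{-1/2}\le\eta\le N$,
\begin{equation}\label{locallaw}
|\tr Q_z(\eta)-N\eta\,\omega(z,\eta)|\le N^\xi .
\end{equation}
\item For $|z|,|w|\le r$ and $N^{-1+\xi}\le\eta\le1$,
\begin{equation}\label{twopoint}
\tr Q_z(\eta)Q_w(\eta)+\tr\wt Q_z(\eta)\wt Q_w(\eta)\le N^\xi\frac{N\eta^2}{d(z,w)^2+\eta}.
\end{equation}
\end{enumerate}
Moreover, for almost every $z$ in the unit disk,
\begin{equation}\label{least}
\PP\big(s_1(X_z)\le N^{-1-\xi}\big)\to0 .
\end{equation}
\end{proposition}

The norm bound is in \cite{YBK}. To compare the rest with the literature, let $G^z$ be the resolvent at $\ii\eta$ of the Hermitization of $X_z$, so that $\operatorname{Im}G^z=\eta^{-1}\diag(\wt Q_z,Q_z)$. Part (a) is the averaged local law for $G^z$ \cite{AEK18,AEK,CES}. Part (b) is the bulk case of the upper bound on $\tr(\operatorname{Im}G^z\operatorname{Im}G^w)$ given by the two-resolvent local law of \cite{CEX}; the weak form with $d(z,w)$ suffices for us. These bounds hold with probability $1-N^{-D}$ for every $D$, hence simultaneously in all parameters by a grid argument. The estimate \eqref{least} follows from \cite{PZ}, which extends \cite{RV} to complex entries and deterministic shifts.

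The function $\log((\eta+\omega)^2+|z|^2)-\omega^2$ has $\eta$-derivative $2\omega$ and tends to $2U(z)$ as $\eta\to0$. At $\eta=N$ it agrees with $u/N$ up to $\OO(N^{-2})$. Integrating \eqref{locallaw} therefore gives, on $\mathcal A(r,\xi)$ and in the range of (a),
\begin{equation}\label{logdet}
u(z,\eta)=2NU(z)+2N\int_0^\eta\omega(z,t)\,\rd t+\OO(N^{2\xi}).
\end{equation}

\begin{lemma}\label{lem:det}
On $\mathcal A(r,\xi)$, let $\|Y-X\|\le N^{-9/10}$, $|z|\le10$ and $j_0\in\{1,2\}$. If $s_{j_0}(Y_z)\ge N^{-16}$, then
\[
\sum_{j\ge j_0}\log s_j(Y_z)=NU(z)+\OO(N^{2/3}).
\]
\end{lemma}

\begin{proof}
Take $\eta=N^{-1/2}$ and write $s_j=s_j(Y_z)$, so that $|s_j-s_j(X_z)|\le N^{-9/10}\le\eta$. The function $s\mapsto\log(s^2+\eta^2)$ is $\eta^{-1}$-Lipschitz. Hence \eqref{logdet} and \eqref{locallaw} give
\[
\frac12\sum_j\log(s_j^2+\eta^2)=NU(z)+\OO(N^{3/5}),\qquad
\sum_j\frac{\eta^2}{s_j^2+\eta^2}\le C\sqrt N .
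\]
The term $j=1$ of the first sum is $\OO(\log N)$. For $j\ge j_0$ we remove $\eta$ by applying $\log(1+x)\le C\frac{x}{1+x}\log N$, valid for $0\le x\le N^{32}$, to $x=\eta^2/s_j^2$.
\end{proof}

\section{A weighted shift inside the matrix}\label{sec:shift}

This section constructs the first perturbation. It makes one singular value exponentially small at every point of the bulk, and keeps the next one polynomially large.

\begin{proposition}\label{prop:plant}
Fix $\e\in(0,1/10)$ and $0<r<r'<1$. On $\mathcal A(r',\e/100)$ there is a matrix $Y$ with $\|Y-X\|\le\frac12N^{-1+\e}$ such that
\[
s_1(Y_z)\le e^{-N^{9/10}}\ \text{ for all }|z|\le r,\qquad
s_2(Y_z)\ge N^{-16}\ \text{ for all }z\in\C .
\]
\end{proposition}

The matrix $X$ is fixed throughout the section. Auxiliary random variables only serve to prove existence. We fix $r<r_1<r_2<r'$ and use the parameters
\begin{equation}\label{scales}
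k=N^{\e/3},\qquad \eta=\frac kN,\qquad h=\frac{k^{1/4}}{\sqrt N},\qquad
\rho=\frac{k^{3/8}}{\sqrt N},\qquad \ell=\Big\lfloor\frac{r_1^2}{h^2}\Big\rfloor .
\end{equation}
Note that $N^{-1/2}\ll h\ll\rho\ll\sqrt\eta$. We omit the argument $\eta$ from $Q_z$, $\wt Q_z$ and $u$. Let $(z_a)$ be the points of $h(\mathbb Z+\ii\mathbb Z)$ with $|z_a|\le r_2$. There are fewer than $N$ of them.

\subsection{Coherent states.}
On $\ell^2(\mathbb N)$, with basis $(e_j)_{j\ge0}$, let $\mathsf a e_j=\sqrt j\,e_{j-1}$, so that $[\mathsf a,\mathsf a^*]=1$. The span of $e_0,\dots,e_{\ell-1}$, identified with $\C^\ell$, is invariant under $\mathsf a$. We let $S$ be the restriction of $h\mathsf a$ to it. For $w\in\C$ define
\[
\psi_w=e^{-|w|^2/2}\sum_j\frac{w^j}{\sqrt{j!}}e_j,\qquad
\psi_{w,n}=\frac{(\mathsf a^*-\bar w)^n}{\sqrt{n!}}\psi_w .
\]
Let $\Psi_n$ be the matrix mapping $x\in\C^\ell$ to the vector $(\psi_{z_a/h,n}^*x)_a$, and let $D=\diag(z_a)$. By definition,
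\begin{equation}\label{ladder}
\Psi_nS=D\Psi_n+h\sqrt{n+1}\,\Psi_{n+1}.
\end{equation}

\begin{lemma}\label{lem:fock}
For fixed $n$ we have $\|\Psi_n\|\le C_n$, and $\|\Psi_0x\|\ge c\|x\|$ for all $x\in\C^\ell$. Moreover $s_1(S_z)\le e^{-c\ell}$ for $|z|\le r$, and $s_2(S_z)\ge h$ for all $z$.
\end{lemma}

\begin{proof}
The commutation relation shows that $|\psi_{w,n}^*\psi_{w',n}|$ is a polynomial in $|w-w'|^2$ times $e^{-|w-w'|^2/2}$, in absolute value. Schur's test gives the first bound.

The sampling theorem of Lyubarskii and Seip--Wallst\'en \cite{Lyu,SW} states that
\[
\sum_{w\in\Lambda}|\psi_w^*x|^2\ge c\|x\|^2\qquad(x\in\ell^2(\mathbb N))
\]
for any square lattice $\Lambda$ of density greater than $1/\pi$. We take $\Lambda=\mathbb Z+\ii\mathbb Z$. For $x\in\C^\ell$ we have $|\psi_w^*x|^2\le\PP(\mathrm{Poisson}(|w|^2)<\ell)\|x\|^2$. The points with $|w|>r_2/h$ therefore contribute $\oo(\|x\|^2)$, and the second bound follows.

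For $|z|\le r$, let $x$ be the projection of $\psi_{z/h}$ on $\C^\ell$. Then $\|x\|^2\ge1/2$, and
\[
\|S_zx\|^2=|z|^2\,\PP\big(\mathrm{Poisson}(|z|^2/h^2)=\ell-1\big)\le e^{-c\ell}.
\]
Finally, for any $z$ and any $y$ in the span of $e_0,\dots,e_{\ell-2}$,
\[
\|S_z^*y\|^2=\|(h\mathsf a^*-\bar z)y\|^2=\|(h\mathsf a-z)y\|^2+h^2\|y\|^2\ge h^2\|y\|^2 .\qedhere
\]
\end{proof}

\subsection{Holomorphic approximate eigenvectors.}
The next lemma holds for any matrix $X$. It provides many holomorphic solutions of $X_zv(z)=\OO(\eta)$ on a disk of radius $\rho$, with an error in a prescribed subspace, as soon as $u$ is not too convex on this disk. For $w\in\C$ let
\[
\overline Q_w=\oint_{|z-w|=\rho}Q_z,\qquad \mathcal E_w=\oint_{|z-w|=\rho}u(z)-u(w).
\]

\begin{lemma}\label{lem:local}
Let $\Sigma$ be an orthogonal projection of rank $d\ge1$ such that $\|(1-\Sigma)\wt Q_w^{1/2}\|^2\le1/2$, and let $\tau=\tr(1-\Sigma)\wt Q_w$. There are $N\times d$ matrices $(V_n,W_n)_{n\ge0}$ such that, with $V_{-1}=0$,
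\begin{gather}
X_wV_n=\rho V_{n-1}+\eta W_n,\qquad V_nV_n^*\le\overline Q_w,\qquad W_nW_n^*\le\Sigma,\label{loc1}\\
\tr V_0V_0^*\ge\tr\wt Q_w-3\tau-\mathcal E_w .\label{loc2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\iota$ be an $N\times d$ isometry with $\iota\iota^*=\Sigma$. Consider the $N\times(N+d)$ matrix polynomial
\[
F(\zeta)=(X_{w+\rho\zeta},\,-\eta\iota),\qquad FF^*=X_{w+\rho\zeta}X_{w+\rho\zeta}^*+\eta^2\Sigma .
\]
We have $\log\det FF^*\le u(w+\rho\zeta)$ everywhere. At the center,
\[
\log\det F(0)F(0)^*=u(w)+\log\det\big(1-\wt Q_w^{1/2}(1-\Sigma)\wt Q_w^{1/2}\big)\ge u(w)-2\tau .
\]
In particular $F(0)$ has rank $N$.

By the Smith normal form, $F=A\,(I_N,0)\,B$, where $A,B$ are square matrix polynomials and $\det B=1$. Let $\Omega$ consist of the last $d$ columns of the matrix polynomial $B^{-1}$. Then $F\Omega=0$ and $\Omega$ has rank $d$ everywhere. Jacobi's identity for complementary minors of $BB^*$ and its inverse gives
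\[
\det FF^*=|\det A|^2\det\Omega^*\Omega .
\]
Since $\log|\det A|$ is subharmonic, it follows that
\begin{equation}\label{energy}
\oint_{|\zeta|=1}\log\det\Omega^*\Omega-\log\det\Omega(0)^*\Omega(0)\le\mathcal E_w+2\tau .
\end{equation}

On the unit circle, $\Omega^*\Omega$ is a positive definite trigonometric polynomial. By the matrix Fej\'er--Riesz theorem \cite{Ros} it equals $O^*O$, where $O$ is a matrix polynomial which is invertible on the closed unit disk. The function $\Phi=\Omega O^{-1}$ is holomorphic on this disk and satisfies $F\Phi=0$. It is an isometry on the circle, hence a contraction inside.

Define $V_n$ and $W_n$ by letting $\sum V_n\zeta^n$ be the first $N$ rows of $\Phi$, and $\sum W_n\zeta^n$ be $\iota$ times the last $d$ rows. The identity in \eqref{loc1} is $F\Phi=0$. The bound on $W_n$ holds because the Taylor coefficients of $\Phi$ are contractions.

For $|\zeta|=1$ and $z=w+\rho\zeta$, the matrix $\diag(I,\iota)\Phi(\zeta)$ is an isometry into the graph $\{(v,\phi):X_zv=\eta\phi\}$. The orthogonal projection on this graph has upper left block $Q_z$. Parseval's identity now gives $\sum_nV_nV_n^*\le\overline Q_w$.

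It remains to prove \eqref{loc2}. Let $t_1,\dots,t_d\in(0,1]$ be the eigenvalues of $\Phi(0)^*\Phi(0)$. As $\log|\det O|$ is harmonic, $-\sum\log t_i$ is the left side of \eqref{energy}. Let $\mathcal P$ be the orthogonal projection on $\ker F(0)$, which is the range of $\Phi(0)$. Then $\mathcal P-\Phi(0)\Phi(0)^*$ is nonnegative, with trace
\[
\sum(1-t_i)\le-\sum\log t_i\le\mathcal E_w+2\tau .
\]
The upper left block of $\mathcal P$ is $1-X_w^*(X_wX_w^*+\eta^2\Sigma)^{-1}X_w$, and its trace is
\[
\eta^2\tr\Sigma(X_wX_w^*+\eta^2\Sigma)^{-1}\ge\tr\Sigma\wt Q_w=\tr\wt Q_w-\tau .
\]
Subtracting the last two estimates proves \eqref{loc2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:plant}.}
Write $\wt Q_a=\wt Q_{z_a}$ and $\overline Q_a=\overline Q_{z_a}$. By \eqref{locallaw},
\begin{equation}\label{traces}
\tr\wt Q_a\ge c_0k,\qquad \tr\wt Q_a\le2k,\qquad\tr\overline Q_a\le2k ,
\end{equation}
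where $c_0>0$ depends only on $r'$. In the bulk, \eqref{logdet} reads
\[
u(z)=N(|z|^2-1)+2k\sqrt{1-|z|^2}+\OO(N^{\e/50}).
\]
The square root is concave, so that
\begin{equation}\label{small}
\mathcal E_{z_a}\le N\rho^2+CN^{\e/50}\le2k^{3/4}.
\end{equation}

\medskip\noindent{\it First step: discarding crowded directions.}
Let $\mathcal F=\sum_a\overline Q_a$ and $\wt{\mathcal F}=\sum_a\wt Q_a$. From \eqref{twopoint} and $h^2,\rho^2\le\eta$ we obtain, for every $a$,
\[
\tr\overline Q_a\mathcal F+\tr\wt Q_a\wt{\mathcal F}
\le CN^{\e/100}\sum_b\frac{N\eta^2}{d(z_a,z_b)^2+\eta}
\le CN^{\e/100}\frac{k^2\log N}{Nh^2}\le k^{5/3}.
\]
Let $P$ and $\wt P$ be the spectral projections on $\{\mathcal F\le k^{5/6}\}$ and $\{\wt{\mathcal F}\le k^2\}$. Since $1-P\le k^{-5/6}\mathcal F$ and $1-\wt P\le k^{-2}\wt{\mathcal F}$,
\begin{equation}\label{clip}
\tr(1-P)\overline Q_a\le k^{5/6},\qquad\tr(1-\wt P)\wt Q_a\le k^{-1/3}.
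\end{equation}

\medskip\noindent{\it Second step: local solutions.}
Let $T$ be a large constant. Let $\Pi_a$ be the projection on the left singular vectors of $X_{z_a}$ with singular value at most $T\eta$, and let $\Sigma_a$ be the projection on the range of $\wt P\Pi_a$.

We have $\Pi_a\le(1+T^2)\wt Q_a$. So $\Sigma_a$ has rank at most $Ck$, and \eqref{clip} gives $\|(1-\wt P)\Pi_a\|^2\le1/2$. The last bound implies $\Sigma_a\le2\wt P\Pi_a\wt P$, and therefore
\begin{equation}\label{frame}
\sum_a\Sigma_a\le C\wt P\wt{\mathcal F}\wt P\le Ck^2 .
\end{equation}
Next, because $(1-\Sigma_a)\wt P\Pi_a=0$,
\[
(1-\Sigma_a)\wt Q_a^{1/2}=(1-\Sigma_a)\Big[(1-\wt P)\wt Q_a^{1/2}\Pi_a+(1-\Pi_a)\wt Q_a^{1/2}\Big].
\]
By \eqref{clip}, the first term in the bracket has Hilbert--Schmidt norm at most $k^{-1/6}$. The second has operator norm at most $1/T$. Its squared Hilbert--Schmidt norm is at most $2T^{-2}\tr\wt Q_{z_a}(T\eta)\le4k/T$.

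For $T$ large enough, Lemma \ref{lem:local} thus applies at $w=z_a$ with $\tau\le c_0k/10$. Call $V_{a,n},W_{a,n}$ the resulting matrices. By \eqref{loc2}, \eqref{traces}, \eqref{small} and \eqref{clip},
\begin{equation}\label{mass}
\tr PV_{a,0}V_{a,0}^*P\ge c_0k/2 .
\end{equation}

\medskip\noindent{\it Third step: superposition.}
Let $g_a$ be independent standard complex Gaussian vectors. Let $\mathsf V_n$ and $\mathsf W_n$ be the matrices with columns $V_{a,n}g_a$ and $W_{a,n}g_a$. By \eqref{loc1},
\begin{equation}\label{chain}
X\mathsf V_n-\mathsf V_nD=\rho\mathsf V_{n-1}+\eta\mathsf W_n .
\end{equation}
We apply Lemma \ref{lem:gauss} below to $\mathsf V_n$, $\mathsf W_n$ and $P\mathsf V_n$. In all three cases each column has a covariance of trace at most $Ck$. The sum of the covariances has norm at most $N$, $Ck^2$ and $k^{5/6}$ respectively, by \eqref{loc1}, \eqref{frame} and the definition of $P$.

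Let $n_0=\lceil72/\e\rceil$. By Markov's inequality there is a realization such that, for all $n\le n_0$,
\begin{equation}\label{norms}
\|\mathsf V_n\|\le N^{2/3},\qquad\|\mathsf W_n\|\le k\log N,\qquad
\|P\mathsf V_n\|\le\sqrt k\log N,\qquad \mathsf V_0^*P\mathsf V_0\ge\frac{c_0k}4 .
\end{equation}
For the last bound we used \eqref{mass}, and that the error in \eqref{gauss2} is $\OO(k^{11/12}\log N)$.

Define
\[
K=\sum_{n=0}^{n_0}\gamma_n\mathsf V_n\Psi_n,\qquad\gamma_n=(h/\rho)^n\sqrt{n!}=k^{-n/8}\sqrt{n!}.
\]
Since $\rho\gamma_{n+1}=h\sqrt{n+1}\,\gamma_n$, the identities \eqref{ladder} and \eqref{chain} telescope:
\[
XK-KS=\eta\sum_{n=0}^{n_0}\gamma_n\mathsf W_n\Psi_n-\rho\gamma_{n_0+1}\mathsf V_{n_0}\Psi_{n_0+1}.
\]
We have $\gamma_{n_0+1}\le N^{-3}$. Hence Lemma \ref{lem:fock} and \eqref{norms} give
\[
\|XK-KS\|\le C\eta k\log N,\qquad\|K\|\le N,
\]
and, for all $x\in\C^\ell$,
\[
\|Kx\|\ge\|PKx\|\ge\big(c\sqrt k-Ck^{3/8}\log N\big)\|x\|\ge c\sqrt k\,\|x\| .
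\]
The matrix $Y_0=X-(XK-KS)(K^*K)^{-1}K^*$ therefore satisfies
\[
Y_0K=KS,\qquad\|Y_0-X\|\le Ck^{3/2}N^{-1}\log N=\oo(N^{-1+\e}).
\]

\medskip\noindent{\it Fourth step: the second singular value.}
Let $\mathcal V$ be the range of $K$ and $P_{\mathcal V}$ the orthogonal projection on it. Set
\[
Y=Y_0+N^{-3}\Gamma(1-P_{\mathcal V}),
\]
where $\Gamma$ has independent standard complex Gaussian entries. With probability tending to one $\|\Gamma\|\le N$, and then $\|Y-X\|\le\frac12N^{-1+\e}$. We still have $YK=KS$. So Lemma \ref{lem:fock} gives $s_1(Y_z)\le Ne^{-c\ell}\le e^{-N^{9/10}}$ for $|z|\le r$.

Fix $|z|\le10$. By Lemma \ref{lem:fock} there is a hyperplane $\mathcal V_z$ of $\mathcal V$, not depending on $\Gamma$, on which $\|Y_zx\|\ge N^{-2}\|x\|$. The image $Y_z\mathcal V_z$ does not depend on $\Gamma$ either.

Let $Z$ be the compression of $Y_z$ from $\mathcal V^\perp$ to $(Y_z\mathcal V_z)^\perp$. It has size $(N-\ell+1)\times(N-\ell)$, and it is a deterministic matrix plus $N^{-3}$ times a standard complex Gaussian one. If $s_1(Z)\le t$, some column is within distance $\sqrt Nt$ of the span of the others. That span has complex codimension at least two, so
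\[
\PP(s_1(Z)\le t)\le N(N^{7/2}t)^4=N^{15}t^4 .
\]
Take $t=N^{-12}$ and suppose that $s_1(Z)>t$. For $x=x_1+x_2\in\mathcal V_z\oplus\mathcal V^\perp$,
\[
\|Y_zx\|\ge\max\big(t\|x_2\|,\ N^{-2}\|x_1\|-14\|x_2\|\big)\ge N^{-15}\|x\| .
\]
This subspace has dimension $N-1$. Thus $s_2(Y_z)\ge N^{-15}$ with probability at least $1-N^{-33}$.

A union bound over a $\frac12N^{-15}$-net of $\{|z|\le10\}$, which has $\OO(N^{30})$ points, gives $s_2(Y_z)\ge N^{-16}$ on this whole disk. Outside the disk the bound is trivial, as $\|Y\|\le4$. \qed

\medskip
The third step used the following consequence of matrix concentration.

\begin{lemma}\label{lem:gauss}
Let $\mathsf Y$ have at most $N$ rows and columns. Assume that its columns are independent, centered, circular complex Gaussian vectors with covariances $C_a$. Let $\sigma^2=\|\sum C_a\|$ and $\theta^2=\max\tr C_a$. Then
\begin{align}
\E\|\mathsf Y\|&\le C\sqrt{\log N}\,(\sigma+\theta),\label{gauss1}\\
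\E\|\mathsf Y^*\mathsf Y-\diag(\tr C_a)\|&\le C\sigma(\sigma+\theta)\log N .\label{gauss2}
\end{align}
\end{lemma}

\begin{proof}
We have $\E\mathsf Y\mathsf Y^*=\sum C_a$ and $\E\mathsf Y^*\mathsf Y=\diag(\tr C_a)$. So \eqref{gauss1} is the bound for matrix Gaussian series \cite[Theorem 4.1.1]{Tro}.

Let $\mathsf Y'$ be an independent copy of $\mathsf Y$. The pair $(\mathsf Y\pm\mathsf Y')/\sqrt2$ has the law of $(\mathsf Y,\mathsf Y')$. Hence $\mathsf Y^*\mathsf Y-\mathsf Y'^*\mathsf Y'$ has the law of $\mathsf Y^*\mathsf Y'+\mathsf Y'^*\mathsf Y$, and by Jensen's inequality the left side of \eqref{gauss2} is at most $2\E\|\mathsf Y^*\mathsf Y'\|$.

Conditionally on $\mathsf Y$, the columns of $\mathsf Y^*\mathsf Y'$ have covariances $\mathsf Y^*C_a\mathsf Y$. By \eqref{gauss1},
\[
\E\|\mathsf Y^*\mathsf Y'\|\le C\sqrt{\log N}\ \E\Big(\sigma\|\mathsf Y\|+\max_a(\tr\mathsf Y^*C_a\mathsf Y)^{1/2}\Big).
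\]
Each $\tr\mathsf Y^*C_a\mathsf Y$ is a nonnegative combination of exponential variables, with mean at most $\sigma^2\theta^2$. Their maximum thus has mean at most $C\sigma^2\theta^2\log N$. A second use of \eqref{gauss1} concludes the proof.
\end{proof}

\section{Prescribing the characteristic polynomial}\label{sec:poles}

We first prove a deterministic pole placement theorem. We then apply it to the matrix built in the previous section.

\subsection{Pole placement with a pointwise bound.}
For a matrix $Y$ and a polynomial $p$ of degree less than $N$, let
\[
\|p\|_Y=\sup_{|z|\le10}\frac{|p(z)|}{\|\adj(z-Y)\|}.
\]

\begin{proposition}\label{prop:poles}
Let $\|Y\|\le4$ and $\sigma\in(0,1]$, and assume that $s_2(Y_z)\ge\sigma$ for all $z\in\C$. If $\deg p<N$ and $\|p\|_Y\le(\sigma/N)^7$, there is a matrix $F$ such that
\[
\chi_{Y+F}=\chi_Y+p,\qquad\|F\|\le CN^2\sigma^{-2}\|p\|_Y .
\]
\end{proposition}

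\begin{proof}
Write $A(z)=\adj(z-Y)$. For $\|H\|\le\sigma/N$,
\[
\|\adj(z-Y+H)\|\le\prod_{j\ge2}\big(s_j(Y_z)+\sigma/N\big)\le e\|A(z)\| .
\]
The adjugate is holomorphic in $H$, so Cauchy's estimate gives
\begin{equation}\label{adjlip}
\|\adj(z-Y+H)-A(z)\|\le CN\sigma^{-1}\|H\|\,\|A(z)\|\qquad\text{for }\|H\|\le\frac\sigma{2N}.
\end{equation}

\medskip\noindent{\it First step: the linearized equation.}
We construct a linear map $p\mapsto\mathcal Tp$, from polynomials of degree less than $N$ to matrices, such that
\begin{equation}\label{linear}
\tr\big(\mathcal Tp\,A(z)\big)=p(z)\ \text{ for all }z,\qquad\|\mathcal Tp\|\le CN^2\sigma^{-2}\|p\|_Y .
\end{equation}
Let $\vartheta$ be a smooth cutoff function, equal to $1$ for $|z|\le5$ and to $0$ for $|z|\ge6$. Set
\[
G(z)=\vartheta(z)\frac{p(z)A(z)^*}{\|A(z)\|_\HS^2}+(1-\vartheta(z))\frac{p(z)}{N\chi_Y(z)}(z-Y).
\]
This function is smooth and bounded on $\C$, it is holomorphic for $|z|>6$, and $\tr(GA)=p$.

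For $|z|\ge5$ we have $|\chi_Y|=s_1(Y_z)\|A\|\ge\|A\|$. Also $\|A'\|\le CN\sigma^{-1}\|A\|$ by \eqref{adjlip}. Hence $Z=\bar\partial G$ is supported in $\{|z|\le6\}$, and
\[
\tr(ZA)=0,\qquad\|Z\|_\HS\le CN^{3/2}\sigma^{-1}\|p\|_Y,\qquad\|G(0)\|\le\|p\|_Y .
\]

Suppose that $z$ is not an eigenvalue of $Y$. Take a singular value decomposition $z-Y=\mathsf U\diag(s_i)\mathsf V^*$, and let $Z'=\mathsf U^*Z\mathsf V$. The relation $\tr(ZA)=0$ reads $\sum_iZ'_{ii}/s_i=0$. Therefore
\[
\frac{|Z'_{11}|}{s_1}\le\frac1\sigma\sum_{i\ge2}|Z'_{ii}| ,
\]
while $s_i+s_j\ge\sigma$ for all $(i,j)\neq(1,1)$. The matrix $B$ with entries $Z'_{ij}/(s_i+s_j)$ thus satisfies $\|B\|_\HS\le C\sqrt N\sigma^{-1}\|Z\|_\HS$.

The matrices $\alpha=\mathsf VB\mathsf V^*$ and $\beta=\mathsf UB\mathsf U^*$ do not depend on the chosen decomposition. They are linear in $p$, continuous in $z$ away from the eigenvalues, and they solve
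\[
(z-Y)\alpha+\beta(z-Y)=Z .
\]
Multiplying by $A$ and taking the trace gives $\chi_Y\tr(\alpha+\beta)=0$, so $\tr(\alpha+\beta)=0$.

Let $\hat\alpha,\hat\beta$ be the convolutions of $\alpha,\beta$ with $1/(\pi z)$. These functions are continuous, bounded by $CN^2\sigma^{-2}\|p\|_Y$, and $\OO(1/|z|)$ at infinity. They satisfy $\bar\partial\hat\alpha=\alpha$, $\bar\partial\hat\beta=\beta$ and $\tr(\hat\alpha+\hat\beta)=0$. It follows that
\[
G(z)-(z-Y)\hat\alpha(z)-\hat\beta(z)(z-Y)
\]
is entire and bounded, hence equal to a constant matrix, which we call $\mathcal Tp$. Its trace against $A(z)$ is $p-\chi_Y\tr(\hat\alpha+\hat\beta)=p$. Evaluating at $z=0$ gives the bound in \eqref{linear}.

\medskip\noindent{\it Second step: a fixed point.}
For $\deg q<N$ let $\mathcal R(q)=\chi_{Y-\mathcal Tq}-\chi_Y-q$, which also has degree less than $N$. By \eqref{linear}, the derivative of $\mathcal R$ at $q$ in the direction $q'$ is the polynomial
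\[
z\mapsto\tr\Big(\mathcal Tq'\,\big[\adj(z-Y+\mathcal Tq)-A(z)\big]\Big).
\]
On the ball $\|q\|_Y\le2\|p\|_Y$ we have $\|\mathcal Tq\|\le\sigma/(2N)$. By \eqref{adjlip}, the above polynomial then has norm at most
\[
CN^6\sigma^{-5}\|q\|_Y\|q'\|_Y\le\tfrac12\|q'\|_Y .
\]
Since $\mathcal R(0)=0$, the map $q\mapsto p-\mathcal R(q)$ is a contraction of this ball. If $q$ is its fixed point, $F=-\mathcal Tq$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:place}.}
We may assume that $\e<1/10$. Fix $\varrho<r<r'<1$, work on $\mathcal A(r',\e/100)$, and let $Y$ be given by Proposition \ref{prop:plant}. By Lemma \ref{lem:det},
\begin{equation}\label{weight}
\log\|\adj(z-Y)\|=NU(z)+\OO(N^{2/3})\qquad\text{for }|z|\le10 .
\end{equation}
Since $|\chi_Y(z)|=s_1(Y_z)\|\adj(z-Y)\|$, we obtain
\begin{equation}\label{chi}
|\chi_Y(z)|e^{-NU(z)}\le
\begin{cases}e^{-N^{9/10}/2}&\text{if }|z|\le r,\\ e^{CN^{2/3}}&\text{if }|z|\le10.\end{cases}
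\end{equation}

Call a polynomial $p$ \emph{negligible} if $\deg p<N$ and $|p|\le e^{NU-N^{4/5}}$ on $\{|z|\le10\}$. Let $q(z)=\prod_{j\le n}(z-\varrho w_j)$. We will find negligible $p_1,p_2$ such that $q$ divides $\chi_Y-p_1-p_2$.

This implies the theorem. Indeed, by \eqref{weight}, Proposition \ref{prop:poles} applies to $p=-p_1-p_2$ with $\sigma=N^{-16}$, and gives a matrix $F$ with $\|F\|\le e^{-N^{4/5}/2}$. We take $E=Y+F-X$. As $s_2(X+E-z)\ge\sigma/2$ for all $z$, each eigenvalue of $X+E$ has only one Jordan block.

For $t\in[0,1]$ and $s\geq0$ define
\[
\Delta(t,s)=U(s)-U(t)-t^2\log(s/t),
\]
with the last term read as $0$ when $t=0$. The function $x\mapsto U(e^x)$ is convex, with slope $t^2$ at $x=\log t$, so $\Delta\ge0$. Moreover $\Delta(t,t)=0$. On $\{s<t\}$, $\Delta$ is strictly increasing in $t$ and decreasing in $s$.

\medskip\noindent{\it First step: removing the low coefficients.}
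Write $\chi_Y=\sum_jc_jz^j$ and $t_j=\sqrt{j/N}$. Cauchy's estimate on the circle of radius $t_j$ gives
\[
|c_jz^j|\le e^{NU(z)-N\Delta(t_j,|z|)}\max_{|w|=t_j}|\chi_Y(w)|e^{-NU(w)}.
\]
By \eqref{chi}, the polynomial $p_1=\sum_{j\le r^2N}c_jz^j$ is negligible. The same estimate shows that $\chi_1=\chi_Y-p_1$ satisfies, for any fixed $s<r$,
\begin{equation}\label{chi1}
|\chi_1(z)|\le e^{NU(z)-N\Delta(r,s)+\oo(N)}\qquad\text{for }|z|\le s .
\end{equation}
The smallness in \eqref{chi} has now been improved to the exponential scale in $N$.

\medskip\noindent{\it Second step: the size of $q$.}
Fix $\delta>0$. We have $\log|z-w|\le\log\max(|z-w|,\delta)$, and the right side is continuous. Its integral against $\nu(\rd w)$ is the average of $U^\nu$ on the circle of radius $\delta$ around $z$. As $\nu\in\mathscr M$, this average is at most $U(z)+\delta$. Therefore
\[
\frac1n\sum_j\log|z-w_j|\le U(z)+\oo(1)
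\]
uniformly on compact sets.

On $\{|z|>1\}\cup\{\infty\}$ the function $U^\nu-\log|z|$ is harmonic, nonpositive, and zero at infinity, so it vanishes. Hence $\frac1n\sum\log|z-w_j|\to\log|z|$ locally uniformly for $|z|>1$.

Let $\kappa=\varrho^2\log\varrho-U(\varrho)$. The function $\varrho^2\log\varrho+\varrho^2U(z/\varrho)$ equals $U(z)+\kappa$ for $|z|\le\varrho$, and $U(z)+\kappa-\Delta(\varrho,|z|)$ for $|z|\ge\varrho$. After rescaling we thus obtain
\begin{equation}\label{qbounds}
\begin{aligned}
|q(z)|&\le e^{N(U(z)+\kappa)+\oo(N)}&&\text{for }|z|\le10,\\
|q(w)|&=e^{N(U(w)+\kappa-\Delta(\varrho,s))+\oo(N)}&&\text{for }|w|=s,
\end{aligned}
\end{equation}
for any fixed $s>\varrho$.

\medskip\noindent{\it Third step: Euclidean division.}
Let $p_2$ be the remainder in the division of $\chi_1$ by $q$. For $s>\varrho$ and $|z|\ne s$, the residue theorem gives
\[
p_2(z)=\chi_1(z)\mathbf 1_{|z|<s}-\frac{q(z)}{2\pi\ii}\int_{|w|=s}\frac{\chi_1(w)}{q(w)}\,\frac{\rd w}{w-z}.
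\]
As $s\downarrow\varrho$, we have $\Delta(\varrho,s)\to0$ and $\Delta(r,s)\to\Delta(r,\varrho)>0$. Fix two distinct radii $s\in(\varrho,r)$ for which $\Delta(\varrho,s)<\Delta(r,s)$. For each $z$, use the one whose circle is farther from $z$. Then \eqref{chi1} and \eqref{qbounds} give
\[
|p_2(z)|\le e^{NU(z)-cN}\qquad\text{for }|z|\le10 .
\]
So $p_2$ is negligible, and $q$ divides $\chi_Y-p_1-p_2$. \qed

\section{Stability and the set of reachable laws}\label{sec:stab}

All spectral measures in this section are supported in $\{|z|\le4\}$. For such measures, weak convergence is equivalent to convergence in $W_1$, and it implies convergence of the potentials in $L^1_{\rm loc}$. We argue along arbitrary sequences of matrices taken from events of probability tending to one.

\subsection{Proof of Theorem \ref{thm:main}(i).}
We may assume that $\e<1/10$. Fix $r<1$ and $\xi=\e/10$, and let
\[
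\mathscr G=\{z:|z|\le r,\ s_1(X_z)\ge N^{-1-\xi}\}.
\]
By \eqref{least} and dominated convergence, the measure of $\{|z|\le r\}\setminus\mathscr G$ tends to zero in probability. We work on $\mathcal A(r,\xi)$, intersected with an event of probability tending to one on which this measure is $\oo(1)$.

Let $\|E\|_\HS\le N^{-1/2-\e}$, where $E$ may depend on $X$. For $z\in\mathscr G$ set
\[
B_z=|X_z^*|^{-1/2}E\,|X_z|^{-1/2}.
\]
We show that $B_z$ is small for most $z$. Let $\eta_j=2^jN^{-1+\xi}$, for those $j\ge0$ such that $\eta_j\le1$. For $N^{-1-\xi}\le s\le4$,
\[
\frac1s\le CN^{2\xi}\sum_j\frac{\eta_j}{s^2+\eta_j^2}.
\]
Applying this to the singular values of $X_z$ gives
\begin{equation}\label{dyadic}
\|B_z\|_\HS^2\le CN^{4\xi}\sum_{i,j}\frac{\|T_z^{ij}E\|_\HS^2}{\eta_i\eta_j},\qquad
T^{ij}_zE=\wt Q_z(\eta_i)^{1/2}E\,Q_z(\eta_j)^{1/2}.
\end{equation}
Each $T_z^{ij}$ is a positive operator on the Hilbert--Schmidt space. By \eqref{twopoint},
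\[
\|T_z^{ij}T_w^{ij}\|\le\big(\tr\wt Q_z(\eta_i)\wt Q_w(\eta_i)\big)^{1/2}\big(\tr Q_z(\eta_j)Q_w(\eta_j)\big)^{1/2}
\le\frac{N^{1+\xi}\eta_i\eta_j}{d(z,w)^2+N^{-1}}.
\]
Consider the map $E\mapsto(T_z^{ij}E)_{|z|\le r}$, with values in $L^2(\rd m)$. Its product with its adjoint has the operator kernel $T^{ij}_zT^{ij}_w$. Schur's test therefore yields
\[
\int_{|z|\le r}\|T_z^{ij}E\|_\HS^2\,\rd m(z)\le CN^{1+\xi}\eta_i\eta_j\|E\|_\HS^2\log N .
\]
Together with \eqref{dyadic}, this gives
\[
\int_{\mathscr G}\|B_z\|_\HS^2\,\rd m(z)\le CN^{5\xi-2\e}(\log N)^3\le N^{-\e}.
\]

So $\|B_z\|_\HS\le1/2$ on $\mathscr G$, apart from a set of measure $\oo(1)$. At such a point, the polar decomposition gives
\[
X_z+E=|X_z^*|^{1/2}(\mathsf U_z+B_z)|X_z|^{1/2}
\]
with $\mathsf U_z$ unitary, and $\big|\log|\det(\mathsf U_z+B_z)|\big|\le2\tr|B_z|\le\sqrt N$. Lemma \ref{lem:det}, with $Y=X$ and $j_0=1$, now gives
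\[
U^{\mu_{X+E}}(z)=\frac1N\log|\det(X_z+E)|=U(z)+\OO(N^{-1/3}).
\]
Any limit point $\nu$ of $\mu_{X+E}$ thus satisfies $U^\nu=U$ almost everywhere on $\{|z|<r\}$. It coincides with $\mu_\circ$ on this disk, so $W_1(\nu,\mu_\circ)\le C(1-r)$ with an absolute constant $C$. Since $r<1$ is arbitrary, the proof is complete. \qed

\subsection{Proof of Theorem \ref{thm:main}(ii) and Corollary \ref{cor:wil}.}
We first show that only elements of $\mathscr M$ can be reached. This is the usual upper semicontinuity of the regularized determinant, as in \cite{Sni}. Let $\|E\|\le\delta_N$. For fixed $\eta\in(0,1)$ and $|z|\le10$, equation \eqref{logdet} gives
\[
U^{\mu_{X+E}}(z)\le\frac{u(z,\eta)}{2N}+\frac{\delta_N}{2\eta}\le U(z)+\eta+\oo(1).
\]
Any limit point $\nu$ therefore satisfies $U^\nu\le U$ almost everywhere on $\{|z|<10\}$, and then everywhere on this disk by subharmonicity. Averaging over the unit circle gives
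\[
\int\log\max(1,|w|)\,\nu(\rd w)\le0,
\]
so $\nu$ is supported in the closed unit disk. The maximum principle for $U^\nu-\log|z|$ extends the inequality $U^\nu\le U$ to all of $\C$. Hence $\nu\in\mathscr M$.

Conversely, let $\nu\in\mathscr M$ and $\varrho<1$, and choose points $w_j$ as in Theorem \ref{thm:place}. With probability tending to one, that theorem provides $E$ with $\|E\|\le\delta_N$ and
\[
W_1(\mu_{X+E},\nu)\le C(1-\varrho)+\oo(1).
\]
We apply this to each element of a finite net of the compact set $\mathscr M$. Letting the mesh tend to zero and $\varrho\to1$ proves (ii).

The upper bounds in Corollary \ref{cor:wil} follow from Theorem \ref{thm:place} with $w_j=0$ and $\varrho^2>\alpha$, together with $\|E\|_\HS\le\sqrt N\|E\|$. The lower bounds follow from Theorem \ref{thm:main}(i), because a measure with an atom of mass $\alpha$ is at distance at least $c(\alpha)>0$ from $\mu_\circ$. \qed

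\end{document}
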